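\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\su}{\widehat{su}}
\newcommand{\pa}{\partial}
\newcommand{\IM}{{\cal I}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Logarithmic lifts from the moment polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\su(2)_{-1/2}$ model has a logarithmic lift, in which the vacuum acquires a Jordan partner. We construct such lifts for general chiral algebras, without free fields. The input is the polytope of charges per unit conformal weight on the associated variety. If it surrounds the origin and its faces of dimension less than $d$ are `thin', the vacuum lies at the bottom of an $L_0$ Jordan cell of size $d+1$, in a module with diagonalizable charges and finite multiplicities. It follows that every simple affine algebra at a non-critical level outside $\ZZ_{\geq0}$ is logarithmic. At all these levels we obtain cells of size $3$ for $A_n$ ($n\geq2$), $4$ for $D_n$, and $5$, $6$, $8$ for $E_6$, $E_7$, $E_8$. We also show that a simple W-algebra of type $A$ with nilpotent associated variety is either $C_2$-cofinite or has such a lift.
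\end{abstract}

\section{Introduction}

Lesage, Mathieu, Rasmussen and Saleur \cite{LMRS} lifted the $\su(2)_{-1/2}$ model to a logarithmic theory by adding two fermionic zero modes to its free-field representation. One zero mode produces relaxed modules. Two produce indecomposable modules $\IM_0$ and $\IM_{1/2}$, on which $L_0$ has Jordan cells of size two. Similar modules had appeared at level $-4/3$ \cite{Gab}, and they were expected at every fractional admissible level.

For $\su(2)$ this is now settled. After further work on the two special levels \cite{AM,Rid}, Adamovi\'c constructed logarithmic modules at all fractional admissible levels \cite{Ad}. Arakawa, Creutzig and Kawasetsu then determined the category of weight modules \cite{ACK}; see \cite{CL,FFR} for its present status.

Much less is available in higher rank. For $\su(3)$, Adamovi\'c, Creutzig and Genra \cite{ACG} found cells of size three at most admissible levels and at generic level. For $k\in-\frac32+\ZZ_{\geq0}$ they found cells of size two and expected larger ones. The projective modules at $k=-3/2$ are the subject of a conjecture in \cite{CRR}. The authors of \cite{ACG} also suggest that every non-rational simple affine algebra has logarithmic modules, and they note the difficulty of proving this. At generic level one can simply induce from a suitable $\g$-module. The problem lies at the levels where null vectors must decouple.

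The constructions just mentioned depend on a realization adapted to each algebra. Our starting point is that none is needed. At any non-critical $k\notin\ZZ_{\geq0}$, one can give a meaning to
\begin{equation}\label{omega2}
 \omega=\tfrac12\left(\log J^+_{-1}+\log J^-_{-1}\right)\Omega ,
\end{equation}
where $\Omega$ is the vacuum. Each logarithm creates a Jordan cell for both $J^3_0$ and $L_0$. In the sum, the contributions to $J^3_0$ cancel and those to $L_0$ add up, so that $L_0\omega=\Omega$.

For a general chiral algebra $V$, the currents $J^\pm$ are replaced by fields at the vertices of a polytope $P$, read off from the associated variety. The sum in (\ref{omega2}) is replaced by a polynomial in logarithms, whose coefficients are intersection numbers on a toric variety. The outcome is Theorem \ref{main}, which bounds the size of Jordan cells from below in terms of the faces of $P$. For affine algebras it gives the following sizes, at every non-critical level $k\notin\ZZ_{\geq0}$:
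\begin{equation}\label{table}
\begin{array}{c|c|c|c|c|c|c}
\g & A_1,\ C_n & A_{n\geq2},\ B_3,\ G_2 & B_{n\geq4},\ D_{n\geq4},\ F_4 & E_6&E_7&E_8\\ \hline
\text{size}&2&3&4&5&6&8
\end{array}
\end{equation}
This proves the existence of logarithmic modules suggested in \cite{ACG} at all non-critical levels, and it supplies the larger cells expected there for $\su(3)$. Admissibility plays no role, so the negative integer levels are included. All these modules have diagonalizable charges and finite multiplicities.

Several ingredients are borrowed. Conjugation by a complex power of an inverted operator is Mathieu's twisted localization \cite{Ma}, used for affine algebras in \cite{DG,FK}. Logarithms produce self-extensions of finite-rank weight modules in \cite{GS}. A localization of vertex algebra modules along commutative subalgebras is studied in \cite{ADS}, and cohomology rings of toric varieties occur as endomorphism rings in \cite{BLPW}. To our knowledge, the gluing of logarithms over the faces of $P$, and the resulting Jordan cells, are new.

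We proceed as follows. Section 2 defines the polytope and states the main result. In section 3 we adjoin inverses and logarithms of modes, and in section 4 we glue them. Affine algebras are treated in section 5, and two further families in section 6. The polynomial needed for the gluing is constructed in the appendix, which is independent of the rest.

\vskip0.3cm
\noindent{\bf Notation}:

\noindent $U$: enveloping algebra of the Lie algebra of modes of $V$;\\
$E_p$: mode attached to a vertex $p$ of $P$;\\
$D_pW$: the module $W$ extended by $E_p^{-1}$ and $\log E_p$;\\
$M_\sigma$: the module $M$ extended in this way for all $p$ in a set $\sigma$;\\
$\IM$: indecomposable module.

\section{Charges, faces and extremal fields}

\subsection{The moment polytope}

Throughout, $V=\bigoplus_{\Delta\in\frac12\ZZ_{\geq0}}V_\Delta$ is a simple vertex operator algebra with $V_0=\CC\Omega$. It is strongly generated by finitely many fields, and we write $b(z)=\sum_n b_{(n)}z^{-n-1}$. We fix a subspace $\h\subset V_1$ with $h_{(0)}h'=0$ for all $h,h'\in\h$. The zero modes $h_0=h_{(0)}$ are assumed diagonalizable on $V$, with rational eigenvalues for $h$ in some basis. The {\em weight} of a vector is the pair $(\mu,\Delta)$ formed by its charge $\mu\in\h^*$ and its conformal weight.

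By a module we mean a weak module. This is a $U$-module satisfying the truncation condition, the vacuum axiom and the Borcherds identity. These conditions pass to direct sums, $U$-submodules and quotients. A module has {\em finite multiplicities} if it is a direct sum of finite-dimensional joint generalized eigenspaces of the $h_0$ and $L_0$. It is a {\em weight module} if, in addition, the $h_0$ are diagonalizable.

Let $R_V=V/C_2(V)$ be Zhu's Poisson algebra. Its reduced quotient is the ring $\CC[X_V]$ of functions on the associated variety \cite{Ar12}. Choose strong generators $b_i$ of weights $(\mu_i,\Delta_i)$, with $\Delta_i>0$. We call $b_i$ {\em essential} if its class in $R_V$ is not nilpotent. The moment polytope is
\begin{equation}
 P=\text{convex hull of $0$ and the points }\mu_i/\Delta_i,\quad b_i\text{ essential}.
\end{equation}
Equivalently, one may use all weights of $\CC[X_V]$ with $\Delta>0$, so $P$ does not depend on the generators.

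Let $F$ be a face of $P$ not containing $0$. Let $A_F\subset\CC[X_V]$ be the span of $1$ and the homogeneous functions with $\mu/\Delta\in F$. This algebra is generated by the essential generators lying on $F$. We call $F$ {\em thin} if the dimensions of the weight spaces of $A_F$ are bounded. There is a simple sufficient condition:
\begin{equation}\label{thin}
 \text{$F$ is thin if the essential generators on $F$ give affinely independent points $\mu_i/\Delta_i$.}
\end{equation}
Indeed, distinct monomials in these generators then have distinct weights.

\subsection{Statement of the result}

For each non-zero vertex $p$ of $P$, choose an essential generator $a_p$ of weight $(\Delta_p\,p,\Delta_p)$, and put $E_p=(a_p)_{(-1)}$. The module to be lifted is denoted $M$. We assume that it is simple and ordinary, that $M/C_2(M)$ is finitely generated over $R_V$, and that every $E_p$ is injective on $M$. The vacuum module $M=V$ always qualifies, by Lemma \ref{extremal} below.

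\begin{theorem}\label{main}
Suppose that $0$ lies in the relative interior of $P$. Let $1\leq d\leq\dim P$, and suppose that all faces of dimension less than $d$ are thin. Let $v\in M$ be a non-zero vector of weight $(\mu_v,\Delta_v)$. Then there is a weight module $\IM\supset M$, generated by a vector $\omega$ of charge $\mu_v$, such that
\begin{equation}
 (L_0-\Delta_v)^d\,\omega=v .
\end{equation}
Every non-zero submodule of $\IM$ contains $M$, so $\IM$ is indecomposable. The largest Jordan cells of $L_0$ on $\IM$ have size $d+1$.
\end{theorem}

\subsection{Growth along a face}

Let $\lambda$ be a real linear form on charges with $\lambda\leq1$ on $P$. We grade by
\begin{equation}
 \deg=\Delta-\lambda(\mu).
\end{equation}
When $0$ is in the relative interior of $P$, every proper face has the form $P\cap\{\lambda=1\}$ for such a $\lambda$.

\begin{lemma}\label{growth}
The degree is bounded below on $V$. If $F=P\cap\{\lambda=1\}$ is a thin face, the weight spaces of $M$ of any fixed degree have bounded dimension.
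\end{lemma}

\begin{proof}
We use Li's filtration \cite{Li,Ar12}, which preserves weight multiplicities. The algebra $\gr V$ is commutative, contains $R_V$, and is generated by the derivatives $\pa^nb_i$. The module $\gr M$ is generated by $M/C_2(M)$, so it is finitely generated over $\gr V$. In characteristic zero the nilradical is stable under derivations. Hence all derivatives of an inessential generator are nilpotent.

We have $\deg\pa^nb_i=n+\Delta_i-\lambda(\mu_i)$, so only finitely many of these variables lie below any given degree. A variable of degree $\leq0$ is either nilpotent, or is an essential generator on $F$, of degree zero. The non-zero monomials therefore have degree bounded below.

Moreover, in each degree there are only finitely many non-zero monomials in the variables other than the essential generators on $F$. Each degree of $\gr M$ is thus a finitely generated module over the subalgebra $B\subset R_V$ generated by the latter. The nilradical of $B$ is nilpotent, and the reduced quotient of $B$ is $A_F$. Filtering by powers of the nilradical gives finitely many layers, each finitely generated over $A_F$. Their weight multiplicities are bounded because $F$ is thin.
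\end{proof}

The hypothesis on the origin is mild. Suppose that the set of weights of $V$ is invariant under $\mu\mapsto-\mu$. If $\lambda\leq1$ on $P$, then $\Delta+\lambda(\mu)$ is also bounded below on $V$. An essential generator has non-zero powers of every order, so $-\lambda\leq1$ on $P$. Hence
\begin{equation}\label{sym}
 P=-P ,
\end{equation}
and $0$ lies in the relative interior. We assume the latter from now until the end of section 4.

\subsection{The modes at the vertices}

Fix a vertex $p$, and write $a=a_p$, $E=E_p$ and $\delta(X)=[X,E]$ for $X\in U$.

\begin{lemma}\label{extremal}
For each $b\in V$ there is an $N$ such that $\delta^N(b_{(n)})=0$ for all $n$. In any $U$-module, the vectors killed by a power of $E$ form a submodule. The operator $E$ is injective on $V$.
\end{lemma}

\begin{proof}
The commutator formula gives
\begin{equation}\label{comm}
 \delta(b_{(n)})=-\sum_{j\geq0}(-1)^j\,(a_{(j)}b)_{(n-1-j)} .
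\end{equation}
Choose $\lambda$ with $\lambda(p)=1$. Then $\deg a=0$, and $a_{(j)}$ lowers the degree by $j+1$. By Lemma \ref{growth}, every sufficiently long product of modes $a_{(j)}$ with $j\geq0$ kills $b$. This proves the first claim.

The second follows from $E^nX=\sum_j\binom nj(-\delta)^j(X)E^{n-j}$. Finally, $E^n\Omega\neq0$ for all $n$ because $a$ is essential. The torsion submodule of $V$ is therefore proper, and it vanishes since $V$ is simple.
\end{proof}

We refer to vectors killed by a power of $E$ as {\em $E$-torsion}. Note also that, by (\ref{comm}), the operators $\delta^j(b_{(n)})$ are combinations of modes $b'_{(n-l)}$, where $b'$ and $l$ range over finite sets independent of $n$ and $j$.

\section{Extension by inverses and logarithms}

We now enlarge a module in two steps. For $\su(2)$, the first step gives twisted relaxed modules, as does the passage to the large algebra in \cite{LMRS}.

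\subsection{Inverting a mode}

Since $\delta$ is locally nilpotent on $U$, the powers of $E$ form an Ore set. For a module $W$, put $W[E^{-1}]=U[E^{-1}]\otimes_UW$. This functor is exact. The kernel and cokernel of $W\to W[E^{-1}]$ are $E$-torsion. Every vector of $W[E^{-1}]$ has the form $E^nw$ with $n\in\ZZ$ and $w\in W$, and
\begin{equation}\label{ore}
 XE^nw=\sum_{j\geq0}\binom njE^{n-j}\,\delta^j(X)\,w .
\end{equation}

Let us check that $W[E^{-1}]$ is a module over $V$ itself, so that all null vectors still decouple. The vacuum axiom is clear from (\ref{ore}). Truncation follows from (\ref{ore}) and the remark after Lemma \ref{extremal}.

An instance of the Borcherds identity reads $\sum_iB_i=0$, where the $B_i$ are linear or quadratic in the modes of finitely many fixed fields. By Lemma \ref{extremal}, one power of $\delta$ kills all the $B_i$. For fixed $w$, only finitely many of the vectors $\delta^j(B_i)w$ are non-zero. Hence
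\begin{equation}
 \sum_iB_i\,E^nw=\sum_j\binom njE^{n-j}\sum_i\delta^j(B_i)\,w .
\end{equation}
On $W$, the operator $\sum_i\delta^j(B_i)$ is an iterated commutator of $E$ with $\sum_iB_i=0$. The right-hand side therefore vanishes.

\subsection{Adjoining its logarithm}

Following \cite{Ma}, define operators on $W[E^{-1}]$ by
\begin{equation}\label{twist}
 X^{(s)}=\sum_{j\geq0}\binom sjE^{-j}\delta^j(X).
\end{equation}
For integer $s$ this equals $E^{-s}XE^s$, so the operators $b_{(n)}^{(s)}$ define a module. Truncation holds uniformly in $s$. On a given vector, each module identity is thus a polynomial identity in $s$. It holds for all integers, so it holds for an indeterminate $s$.

Fix $d\geq1$. We may then substitute $s=\Delta_p^{-1}\pa_p$, where $\pa_p=\pa/\pa y_p$ acts on polynomials of degree at most $d$. This defines a module
\begin{equation}
 D_pW=W[E_p^{-1}]\otimes\CC[y_p]_{\leq d}.
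\end{equation}
One should think of $y_p$ as $\Delta_p^{-1}\log E_p$. The following properties are read off from (\ref{twist}).

\medskip
\noindent(D1) $D_p$ is a functor. The map $w\mapsto w\otimes1$ is a natural homomorphism $\eta_p:W\to D_pW$. The operator $\pa_p$ is a natural endomorphism of $D_pW$, with $\pa_p\eta_p=0$ and $\pa_p^{d+1}=0$.

\noindent(D2) The degree in $y_p$ filters $D_pW$ with $d+1$ layers, each isomorphic to $W[E_p^{-1}]$.

\noindent(D3) On $D_pW$, the charge $h_0$ acts as $h_0\otimes1+p(h)\pa_p$, and $L_0$ acts as $L_0\otimes1+\pa_p$.

\medskip
\noindent For (D3) one uses $\delta(h_0)=\Delta_p\,p(h)E_p$ and $\delta(L_0)=\Delta_pE_p$.

In particular, $D_pV$ has Jordan cells of size $d+1$ for the charges, with $d$ arbitrary. These are the Lie-type cells asked about at the end of \cite{LMRS}; for the $\beta\gamma$ system such cells are studied in \cite{BN}. Our task is to cancel them while keeping those of $L_0$.

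\subsection{Several logarithms}

Order the vertices of $P$. For a set of vertices $\sigma=\{p_1<\dots<p_n\}$, put
\begin{equation}
 M_\sigma=D_{p_1}\cdots D_{p_n}M,\qquad M_\emptyset=M .
\end{equation}
The $E_p$ need not commute, since we only compose functors.

The module $M_\sigma$ carries commuting endomorphisms $\pa_p$ for $p\in\sigma$. We set $\pa_p=0$ on $M_\sigma$ when $p\notin\sigma$. For $\tau\subset\sigma$, inserting the maps $\eta_p$ with $p\in\sigma\setminus\tau$ gives a homomorphism $\iota_{\sigma\tau}:M_\tau\to M_\sigma$. By naturality, these maps compose transitively and commute with all the $\pa_p$.

Let $f$ be a polynomial in the $y_p$, $p\in\sigma$, of degree at most $d$ in each variable. Tensoring $v$ successively with powers of the $y_p$ defines a vector $fv\in M_\sigma$. This notation is compatible with the $\iota_{\sigma\tau}$, and $\pa_p(fv)=(\pa_pf)v$. By (D3),
\begin{equation}\label{action}
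 (h_0-\mu_v(h))\,fv=\Big(\sum_pp(h)\,\pa_pf\Big)v,\qquad
 (L_0-\Delta_v)\,fv=\Big(\sum_p\pa_pf\Big)v .
\end{equation}

\begin{lemma}\label{finite}
If $\sigma$ lies on a thin face, then $M_\sigma$ has finite multiplicities.
\end{lemma}

\begin{proof}
Write the face as $P\cap\{\lambda=1\}$. Consider modules that are direct sums of generalized weight spaces whose dimensions are bounded in each fixed degree. By Lemma \ref{growth}, $M$ is one of them.

Let $W$ be such a module and let $p\in\sigma$. The generalized weight space of $W[E_p^{-1}]$ at a weight $x$ is the direct limit, under $E_p$, of those of $W$ at the weights $x+n(\Delta_p\,p,\Delta_p)$. These all have the same degree, so $W[E_p^{-1}]$ obeys the same bounds as $W$. By (D2), the bounds for $D_pW$ are $d+1$ times larger. The claim follows by induction.
\end{proof}

\section{The logarithmic lift}

\subsection{A consistent choice of logarithms}

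We need to add vectors belonging to different modules $M_\sigma$. The danger is that identifying these modules along the maps $\iota_{\sigma\tau}$ might kill $M$. We rule this out by mapping all of them into the injective hull $I$ of $M$ in the category of $U$-modules. Recall that $\Hom_U(-,I)$ is exact, and that every non-zero submodule of $I$ contains the simple module $M$.

\begin{lemma}\label{glue}
There are homomorphisms $\phi_\sigma:M_\sigma\to I$, one for each set of vertices, such that $\phi_\emptyset$ is the inclusion and $\phi_\sigma\iota_{\sigma\tau}=\phi_\tau$ whenever $\tau\subset\sigma$.
\end{lemma}

\begin{proof}
The $E_p$-torsion of $I$ is a submodule that does not contain $M$, so it is zero. Hence $\Hom_U(T,I)=0$ for every $E_p$-torsion module $T$. By exactness,
\begin{equation}
 \Hom_U(W[E_p^{-1}],I)\simeq\Hom_U(W,I).
\end{equation}
Together with (D2), this shows that restriction along $\eta_p$ maps $\Hom_U(D_pW,I)$ onto $\Hom_U(W,I)$, and that the first space has $d+1$ times the dimension of the second. Also $\Hom_U(M,I)=\CC$, by Schur's lemma. Therefore $H_\sigma=\Hom_U(M_\sigma,I)$ has dimension $(d+1)^{|\sigma|}$, and it contains an element $\psi$ with $\psi\iota_{\sigma\emptyset}=\phi_\emptyset$.

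By composition, $H_\sigma$ is a module over the ring
\begin{equation}
 C_\sigma=\CC[\pa_p:p\in\sigma]/(\pa_p^{d+1}:p\in\sigma),
\end{equation}
which has the same dimension. Every non-zero ideal of $C_\sigma$ contains $\prod_p\pa_p^d$. This element sends $(\prod_py_p^d)v$ to a non-zero multiple of $v$, so it does not annihilate $\psi$. Thus any $\psi$ extending $\phi_\emptyset$ is a free generator of $H_\sigma$.

We now construct $\phi_\sigma$ by induction on $|\sigma|$. Choose $\psi\in H_\sigma$ as above. For $\tau\subsetneq\sigma$, the map $\psi\iota_{\sigma\tau}$ is a free generator of $H_\tau$. Hence $\phi_\tau=\psi\iota_{\sigma\tau}u_\tau$ for a unique $u_\tau\in C_\tau$. Let $\tau'\subset\tau$. By uniqueness and the induction hypothesis, $u_{\tau'}$ is obtained from $u_\tau$ by setting to zero the variables outside $\tau'$.

Define $u\in C_\sigma$ as follows. A monomial involving exactly the variables of $\tau\subsetneq\sigma$ has the same coefficient as in $u_\tau$. A monomial involving all the variables has coefficient zero. Then $u$ restricts to every $u_\tau$, and $\phi_\sigma=\psi u$ has the required property.
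\end{proof}

Now let $f$ be any polynomial in the $y_p$, of degree at most $d$ in each variable. We define $fv\in I$ one monomial at a time, using $\phi_\sigma$ for any $\sigma$ containing the variables of that monomial. By Lemma \ref{glue}, the choice of $\sigma$ does not matter, and (\ref{action}) holds in $I$.

\subsection{The indecomposable module}

We can now prove Theorem \ref{main}. The appendix provides a homogeneous polynomial $f$ of degree $d$ with three properties:
\begin{equation}\label{f}
\begin{array}{ll}
\text{(i)}&\text{the variables of each monomial lie on one face of dimension less than $d$;}\\[2pt]
\text{(ii)}&\sum_pp(h)\,\pa_pf=0\ \text{ for all }h\in\h;\\[2pt]
\text{(iii)}&(\sum_p\pa_p)^df=1 .
\end{array}
\end{equation}
Put $\omega=fv$ and $\IM=U\omega\subset I$.

By (i), $\IM$ lies in a finite sum of images $\phi_\sigma(M_\sigma)$, with each $\sigma$ on a thin face. It is therefore a $V$-module, and it has finite multiplicities by Lemma \ref{finite}.

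By (ii) and (\ref{action}), $\omega$ is an eigenvector of every $h_0$. Since $U$ is graded by charge, the $h_0$ are diagonalizable on $\IM$.

By (iii) and (\ref{action}), $(L_0-\Delta_v)^d\omega=v$ and $(L_0-\Delta_v)^{d+1}\omega=0$. This is a cell of size $d+1$. The nilpotent part of $L_0$ commutes with $U$ and $\omega$ generates $\IM$, so there is no larger cell.

Finally, every non-zero submodule of $\IM\subset I$ contains $M$. This completes the proof. \qed

\medskip
Thinness entered only through the multiplicities. If $P=-P\neq\{0\}$, a multiple of $(y_p+y_{-p})^d$ satisfies (ii) and (iii) for every $d$. It yields cells of any size, but with no control on the weight spaces. The size of a cell is thus informative only when finite multiplicities are required.

\section{Lifts of the affine models}

In this section $V=L_k(\g)$ is the simple affine algebra of a simple Lie algebra $\g$, with its Sugawara conformal vector. We take $k\neq-h^\vee$, and $\h$ is the Cartan subalgebra. Long roots have squared length two, and $\theta$ is the highest root.

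\begin{theorem}\label{affine}
If $k\notin\ZZ_{\geq0}$, every simple ordinary $L_k(\g)$-module embeds in an indecomposable weight module with an $L_0$ Jordan cell of the size given in (\ref{table}). In particular, $L_k(\g)$ has a logarithmic weight module if and only if $k\notin\ZZ_{\geq0}$.
\end{theorem}

For $k\in\ZZ_{\geq0}$, every weak module is a direct sum of simple ordinary modules \cite{DLM}, so there are no cells. We assume $k\notin\ZZ_{\geq0}$ and verify the hypotheses of Theorem \ref{main}.

\subsection{The root polytope}

Let $M$ be a simple ordinary module, with highest-weight vector $v$ of dominant integral weight $\Lambda$. Its top space generates $M/C_2(M)$ over $R_V$. We have
\begin{equation}
 (f^\theta_1)^n(e^\theta_{-1})^n\,v=n!\prod_{j=0}^{n-1}\big(k-(\Lambda,\theta)-j\big)\,v\neq0 ,
\end{equation}
because $(\Lambda,\theta)\in\ZZ_{\geq0}$. The $e^\theta_{-1}$-torsion is a submodule of $M$, so $e^\theta_{-1}$ is injective.

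For $M=V$, this shows that $(e^\theta_{-1})^n\Omega$ is a non-zero vector of weight $(n\theta,n)$. The space $C_2(V)$ is spanned by monomials in negative modes of the currents with at least one mode $\leq-2$. At conformal weight $n$, such a monomial has fewer than $n$ factors, so it cannot have charge $n\theta$. Hence $e^\theta$ is essential.

The Weyl group carries both statements to all long roots. Thus $P$ is the convex hull of the roots, its vertices are the long roots, and all $E_p$ are injective on $M$. The origin is interior, and $\dim P$ is the rank of $\g$.

\subsection{Thin faces and the extended Dynkin diagram}

Up to the Weyl group, a proper face $F$ is the set where a dominant form $\lambda\neq0$ takes its maximum $\lambda(\theta)$. In the extended Dynkin diagram, keep the node $0$ and the simple roots killed by $\lambda$. Let $J$ be the connected component of the node $0$ in this subdiagram.

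A root $\beta$ lies on $F$ exactly when $\theta-\beta$ is a sum of simple roots killed by $\lambda$. Since the support of a root is connected, this means that the affine root $\alpha_0+\theta-\beta$ is supported on $J$. The sums of simple roots along paths in $J$ starting at the node $0$ are affine roots of this kind. It follows that $\dim F=|J|-1$.

Suppose that $J$ is a simply-laced chain with the node $0$ at one end. Then these $|J|$ sums are the only positive roots supported on $J$ that involve $\alpha_0$. The roots on $F$ are affinely independent, and $F$ is thin by (\ref{thin}).

Theorem \ref{main} therefore applies whenever $d\leq{\rm rank}\,\g$ and every connected subdiagram containing the node $0$, with at most $d$ nodes, is such a chain. The largest such $d$ is found by inspection:
\begin{center}
\begin{tabular}{l|c|l}
$\g$&$d$&obstruction at $d+1$ nodes\\ \hline
$A_1$, $C_n$&1&multiple bond\\
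$A_n$, $n\geq2$&2&the node $0$ has two neighbours\\
$B_3$, $G_2$&2&multiple bond\\
$B_n$, $D_n$, $n\geq4$&3&subdiagram $D_4$\\
$F_4$&3&multiple bond\\
$E_6$&4&subdiagram $D_5$\\
$E_7$&5&subdiagram $D_6$\\
$E_8$&7&subdiagram $D_8$
\end{tabular}
\end{center}
This proves Theorem \ref{affine}. \qed

\subsection{The $\su(2)$ and $\su(3)$ models revisited}

For $\su(2)$, the polytope is a segment and $f=\frac12(y_++y_-)$, which is (\ref{omega2}). Differentiating the identity $J^+_1(J^-_{-1})^s\Omega=s(k-s+1)(J^-_{-1})^{s-1}\Omega$ at $s=0$ gives
\begin{equation}
 J^+_1\omega=\tfrac12(k+1)\,(J^-_{-1})^{-1}\Omega,\qquad
 J^-_{-1}J^+_1\omega=\tfrac12(k+1)\,\Omega .
\end{equation}
At $k=-1/2$, this is the pattern found for $\IM_0$ in \cite{LMRS}. The mode $J^+_1$ leads from $\omega$ into a twisted relaxed module, and $J^-_{-1}$ returns to $\Omega$ rather than to $\omega$.

At any fractional admissible level, our module is the projective cover of the vacuum. Indeed, by \cite{ACK} that cover is also the injective hull among finitely generated weight modules, and it contains $V$ only as its top and its socle. The module $\IM$ embeds in it and has $V$ twice as a composition factor, so the two coincide.

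For $\su(3)$, the polytope is a hexagon. Numbering the roots cyclically, one may take
\begin{equation}
 f=\frac1{12}\sum_{j\in\ZZ/6}\big(2y_jy_{j+1}-y_j^2\big).
\end{equation}
Property (ii) holds because each root is the sum of its two neighbours, and (i) and (iii) are immediate. Thus $L_0^2\,f\Omega=\Omega$. This gives a cell of size three at all the levels of Theorem \ref{affine}, including $k\in-\frac32+\ZZ_{\geq0}$.

\section{Further lifts}

\subsection{Varieties of dimension twice the rank}

Thinness sometimes follows from Poisson geometry alone.

\begin{theorem}\label{half}
Suppose that $X_V$ is irreducible and generically symplectic, that $0$ lies in the relative interior of $P$, and that $\dim X_V=2\dim P>0$. Then Theorem \ref{main} applies with $d=\dim P$, and gives a cell of size $\frac12\dim X_V+1$.
\end{theorem}

\begin{proof}
Put $r=\dim P$, and let $F=P\cap\{\lambda=1\}$ be a facet. The degree is non-negative on $\CC[X_V]$, its zero part is $A_F$, and the Poisson bracket lowers it by one. So $A_F$ is Poisson commutative, and its transcendence degree is at most $\frac12\dim X_V=r$.

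The algebra $A_F$ contains $r$ functions with linearly independent weights. Suppose that it also contained two linearly independent functions of the same weight. Their ratio would be a non-constant rational function of weight zero, which would raise the transcendence degree to at least $r+1$. The weight spaces of $A_F$ therefore have dimension at most one. All facets are thin, and so are their faces.
\end{proof}

For example, take $\g=C_n$ and $k\in-\frac12+\ZZ_{\geq0}$. Then $X_V$ is the closure of the minimal nilpotent orbit, of dimension $2n$ \cite{Ar15}. We obtain cells of size $n+1$, in place of the value $2$ in (\ref{table}). At $k=-1/2$, cells of this size can also be obtained from tensor products of the logarithmic $\beta\gamma$ modules of \cite{AW}.

\subsection{W-algebras}

Let $V={\cal W}_k(\g,e)$ be the simple W-algebra attached to a nilpotent element $e$, with the Dynkin grading and $k\neq-h^\vee$. Complete $e$ to an $sl_2$-triple. Let $\h$ be a Cartan subalgebra of the centralizer of the triple, and let $\mathfrak l$ be the centralizer of $\h$ in $\g$. The algebra $V$ has one strong generator for each $sl_2$-multiplet in $\g$. A multiplet of spin $j$ gives a generator of conformal weight $j+1$ and of the same charge \cite{KW}. The variety $X_V$ lies in the Slodowy slice through $e$.

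\begin{theorem}\label{W}
Let $\g=sl_N$ with $e$ arbitrary, or let $\g\neq G_2$ with $e$ minimal. If $\h$ acts non-trivially on $X_V$, then $V$ embeds in an indecomposable weight module containing a vector $\omega$ with $L_0\omega=\Omega$. If $X_V$ lies in the nilpotent cone, then either this happens or $V$ is $C_2$-cofinite.
\end{theorem}

\begin{proof}
Take a Chevalley involution acting as $-1$ on $\h$ and on the neutral element of the triple. It sends the triple to a triple of $\mathfrak l$ with opposite neutral element, and the two are conjugate under the adjoint group of $\mathfrak l$. Composing, we get an automorphism of $\g$ that fixes the triple and acts as $-1$ on $\h$. It induces an automorphism of the BRST complex, and hence of $V$, which preserves $L_0$ and reverses the charges. So $P=-P$ by (\ref{sym}). A non-trivial action of $\h$ on $X_V$ means that $\dim P\geq1$.

By (\ref{thin}), the vertices are thin if the charged generators give pairwise distinct points $\mu/\Delta$. For $sl_N$, let $e$ have Jordan blocks of sizes $q_1,\dots,q_m$. The charged generators have weights
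\begin{equation}
 \big(\epsilon_i-\epsilon_j,\ \tfrac12|q_i-q_j|+1+s\big),\qquad i\neq j,\quad 0\leq s<\min(q_i,q_j),
\end{equation}
where the $\epsilon_i-\epsilon_j$ form a root system $A_{m-1}$. The points are distinct.

For minimal $e$, the charged generators have weights $(\beta,1)$ and $(\gamma-\frac12\theta,\frac32)$. Here $\beta$ and $\gamma$ are roots with $(\beta,\theta)=0$ and $(\gamma,\theta)=1$, each occurring once. A coincidence would require $\gamma=\frac12\theta+\frac32\beta$. This forces $(\beta,\beta)\leq\frac23$, which occurs only for $G_2$. In both cases, Theorem \ref{main} applies with $d=1$.

Finally, suppose that $\h$ acts trivially on $X_V$. Then $X_V$ lies in the Slodowy slice of $\mathfrak l$ through $e$. In both cases $e$ is principal in $\mathfrak l$, so by Kostant's theorem this slice meets the nilpotent cone only at $e$. If $X_V$ lies in the nilpotent cone, it is therefore a point, and $V$ is $C_2$-cofinite.
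\end{proof}

The last hypothesis holds at every admissible level when $e\in X_{L_k(\g)}$. Indeed, $V$ is then a quotient of the reduction of $L_k(\g)$, whose associated variety is the intersection of the slice with a nilpotent orbit closure \cite{Ar15}.

\section{Conclusion}

We have extended the logarithmic lift of $\su(2)_{-1/2}$ to chiral algebras whose moment polytope has enough thin faces. The two fermionic zero modes are replaced by logarithms of the modes at the vertices. The charges stay diagonalizable because of the linear relations among toric divisors, while the Jordan cell of $L_0$ survives because an ample class has positive volume. Among the consequences is a logarithmic lift of every non-integrable simple affine algebra at non-critical level, with cells of size up to eight.

Some questions are left open. Our cell sizes are lower bounds for what the algebra admits. They are optimal for $\su(2)$ at fractional admissible level by \cite{ACK}, and Theorem \ref{half} shows that (\ref{table}) can be exceeded at special levels. We have not proved a matching upper bound in higher rank, nor that $\IM$ is projective there. We have also constructed modules only, and have not addressed their fusion or their place in a modular invariant.

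\appendix

\section{The volume polynomial}

Let $P$ be a rational polytope of dimension $r$ with the origin in its relative interior, and let $1\leq d\leq r$. We construct a homogeneous polynomial of degree $d$ satisfying (\ref{f}). The facts about toric varieties used here can be found in chapters 3 and 5 of \cite{Fu}.

The cones over the proper faces of $P$ form a complete fan in the span of $P$. Let $Y$ be its toric variety. Triangulate the boundary of $P$ without adding vertices. This gives a complete simplicial toric variety $Y'$ and a birational morphism $\pi:Y'\to Y$.

Consider the piecewise linear function equal to $1$ at the vertex $p$ and to $0$ at the other vertices. It defines a class $x_p\in H^2(Y',\QQ)$, which is a positive multiple of the invariant divisor of the ray through $p$. Globally linear functions give the zero class, so
\begin{equation}\label{linear}
 \sum_pp(h)\,x_p=0 .
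\end{equation}
The class $\ell=\sum_px_p$ corresponds to the function equal to $1$ on the boundary of $P$. This function is linear on each cone of the fan of $Y$ and strictly convex with respect to that fan. Hence $\ell$ is the pull-back of an ample class on $Y$, and $\int_{Y'}\ell^r>0$. Put
\begin{equation}
 f(y)=\frac{\int_{Y'}\big(\sum_py_px_p\big)^d\,\ell^{\,r-d}}{d!\,\int_{Y'}\ell^r}.
\end{equation}
Differentiation with respect to $y_p$ inserts a factor $x_p$. Property (ii) thus follows from (\ref{linear}), and (iii) from the normalization.

For (i), consider a monomial whose variables form the set $\tau$. Its coefficient is the integral of a multiple of $\ell^{\,r-d}\prod_{p\in\tau}x_p$. The product over $\tau$ vanishes unless $\tau$ is a simplex of the triangulation. In that case it is a multiple of the class of the orbit closure $Z_\tau$.

Let $F$ be the smallest face of $P$ containing $\tau$. Then $\pi$ maps $Z_\tau$ into the orbit closure attached to $F$, which has dimension $r-1-\dim F$. If $\dim F\geq d$, this dimension is less than $r-d$. The class $\ell^{\,r-d}$ then restricts to zero on $Z_\tau$, and the coefficient vanishes. This proves (i).

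\end{document}
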